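# Regularity and uniqueness for the two-dimensional Navier–Stokes–Fourier system with temperature-dependent viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an incompressible heat-conducting Newtonian fluid on the two-dimensional torus, with viscous heating. The viscosity and the heat conductivity are smooth functions of the temperature, bounded above and away from zero. The viscosity is slowly varying at infinity, as every bounded monotone law is. We prove that every finite-energy weak solution is smooth for positive times, and that weak solutions with Hölder continuous initial data are unique. Nothing is assumed to be small. In every dimension we also show that a smooth solution cannot blow up while its velocity stays bounded, and that smooth solutions of the Stokes–Fourier system never blow up.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$, and $\Omega_T=\mathbb T^d\times(0,T)$, where $T<\infty$ is arbitrary. We study

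$$
\begin{aligned}
\partial_t v+\operatorname{div}(v\otimes v)+\nabla\pi&=\operatorname{div}\big(2\nu(\theta)Dv+H\big),\qquad \operatorname{div}v=0,\\
\partial_t\theta+\operatorname{div}(\theta v)&=\operatorname{div}(\kappa(\theta)\nabla\theta)+2\nu(\theta)|Dv|^2 .
\end{aligned}\tag{1}
$$

Here $Dv$ is the symmetric gradient and $H$ is a given symmetric tensor field, smooth on $\mathbb T^d\times[0,T]$. Every smooth force with zero spatial mean has the form $\operatorname{div}H$. The *Stokes–Fourier system* is (1) without the two convective terms.

Fix $\theta_*>0$. We assume:

* **(H1)** $\nu,\kappa\in C^\infty([\theta_*,\infty))$ and $0<\lambda\le\nu,\kappa\le\Lambda$.
* **(H2)** $\displaystyle\lim_{s\to\infty}\ \sup_{s\le s'\le2s}|\nu(s')-\nu(s)|=0$.

Under (H1), condition (H2) holds if $\nu$ is monotone, if it has a limit at infinity, or if $s\nu'(s)\to0$. It places no restriction on any bounded range of temperatures. For example, the Arrhenius law $\nu=\nu_0e^{A/\theta}$ is allowed for every $A$.

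Put $K(s)=\int_{\theta_*}^s\kappa$. For $d=2$, a **weak solution** with data $(v_0,\theta_0)$ is a pair $(v,\theta)$ with the following properties. The field $v\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ is divergence free and solves the momentum equation with $v(0)=v_0$ in the usual weak sense. The function $\theta\ge\theta_*$ belongs to $L^s(\Omega_T)$ for all $s<2$. With $f=2\nu(\theta)|Dv|^2$, it satisfies

$$
\int_{\Omega_T}\big(\theta\,\partial_t\zeta+\theta v\cdot\nabla\zeta+K(\theta)\Delta\zeta+f\zeta\big)+\int_{\mathbb T^2}\theta_0\zeta(0)=0 \tag{2}
$$

for all smooth $\zeta$ with $\zeta(T)=0$. No entropy inequality or renormalization property is required.

**Theorem 1.** *Let $d=2$ and assume (H1), (H2). Let $v_0\in L^2$ be divergence free and let $\theta_*\le\theta_0\in L^1$.*

*(a) A weak solution exists, and every weak solution is $C^\infty$ on $\mathbb T^2\times(0,T]$.*

*(b) If $v_0$ and $\theta_0$ are Hölder continuous, with any positive exponent, the weak solution is unique. It is bounded, and for some $\delta>0$,*

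$$\|\nabla v(t)\|_\infty+\|\nabla\theta(t)\|_\infty\le Ct^{\delta-1/2}.\tag{3}$$

**Theorem 2.** *Let $d\ge2$ and assume (H1), (H2). Let $(v,\theta)$, with $\theta\ge\theta_*$, be a smooth solution of (1) on $\mathbb T^d\times[0,T)$. If $v$ is bounded, the solution extends smoothly to $t=T$. For the Stokes–Fourier system this holds with no assumption on $v$.*

One may modify $\nu$ and $\kappa$ above $\sup\theta$. Theorem 1 therefore also shows that, for *arbitrary* smooth positive $\nu,\kappa$, a two-dimensional weak solution with bounded temperature is smooth for $t>0$.

### Previous results

The existence of weak solutions for systems of this type is well understood; see Consiglieri [Co] and Bulíček, Feireisl and Málek [BFM]. Recent work constructs weak solutions satisfying the entropy equality [ABK] and, in two dimensions, having a temperature that is continuous in time [CT]. The existence statement in Theorem 1 is included only for completeness.

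The best large-data regularity results I know of are the following.

* Bulíček, Kaplický and Málek [BKM] prove $L^2$-maximal regularity for the periodic Stokes–Fourier system, for a restricted class of viscosities that includes Arrhenius-type laws.
* Bulíček, Málek and Shilkin [BMS] construct classical periodic planar flows under structural assumptions on the stress that cover Ladyzhenskaya and power-law type fluids.
* The paper [GW] constructs global strong solutions of a planar initial-boundary value problem, with variable density, for $\nu=\theta^\alpha$ and $\kappa=\theta^\beta$, provided $\alpha$ is small.

To my knowledge, large-data regularity and uniqueness were open for the Newtonian system (1) with a general bounded monotone viscosity, even on $\mathbb T^2$. Theorem 1 settles this case, and it applies to all weak solutions. We do not treat physical boundaries, or uniqueness for data that are only in $L^2\times L^1$. For unbounded or degenerate coefficients we obtain only the criterion stated after Theorem 2.

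### Method

We follow the strategy that Glitzky and Liero [GL] use for a drift-diffusion model of solar cells. One freezes a given weak solution in the coefficients of a single equation and solves that equation by scalar parabolic theory. One then identifies the result with the given solution, and uses the improved gradient bounds in a Gronwall argument.

For (1) this does not suffice by itself. The source in the frozen heat equation is too rough to give a continuous temperature, and scalar theory does not apply to the Stokes system. The additional ingredient is to use only the *sign* of the source.

The infima of a supersolution over shrinking cylinders increase. By the weak Harnack inequality, they increase by a definite amount at every scale where $\nu(\theta)$ oscillates. Such scales therefore have density zero, uniformly in the base point (Section 3). This property can replace continuity of the viscosity in Morrey estimates for the Stokes system (Section 4).

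Telescoping the weak Harnack inequality is familiar from elliptic systems [GG]. The asymptotic constancy of a one-sided solution near a point was recently used for chemotaxis by Shi, Wang and Yang [SWY].

## 2. Notation and classical tools

Functions on $\mathbb T^d$ are viewed as periodic functions on $\mathbb R^d$. Put $n=d+2$ and $r_j=2^{-j}$. For $z=(x_0,t_0)$ with $0<t_0<T$, let $Q_r=Q_r(z)=B_r(x_0)\times(t_0-r^2,t_0)$. Integrands are extended by zero outside $0<t<T$. Set

$$[g]_r=[g]_{z,r}=\Big(r^{-n}\int_{Q_r(z)}|g|^2\Big)^{1/2}.$$

For $\beta>0$, write $g\in\mathcal M_\beta$ if $g\in L^2(\Omega_T)$ and $[g]_{z,r}\le Cr^{-\beta}$ for all $z$ and all $r\le1$. These spaces increase with $\beta$, and $L^s(\Omega_T)\subset\mathcal M_{n/s}$ for $2\le s<\infty$. By periodicity,

$$[g]_{z,R}\le CR^{-1}\|g\|_{L^2(\Omega_T)}\qquad(R\ge1).\tag{4}$$

**The Stokes system with constant viscosity.** Let $\mathbb P$ be the Leray projection. For $b\in[\lambda,\Lambda]$ put

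$$S_bG(t)=\int_0^te^{b(t-s)\Delta}\,\mathbb P\operatorname{div}G(s)\,ds .$$

This is convolution on $\mathbb R^d\times\mathbb R$ with a kernel $O_b$ supported in $t>0$. It annihilates functions of $t$ alone. We use the Oseen kernel bounds, maximal regularity, and the Hardy–Littlewood–Sobolev inequality (see [LR]):

$$|\nabla^mO_b(x,t)|\le C(|x|+\sqrt t)^{1-n-m}\qquad(m=0,1),\tag{5}$$

$$\|\nabla S_bG\|_s\le C\|G\|_s,\qquad \|S_bG\|_{s^*}\le C\|G\|_s,\qquad \frac1{s^*}=\frac1s-\frac1n,\quad 1<s<n.\tag{6}$$

The estimates (6) hold both on $\mathbb R^d\times(0,T)$ and on $\Omega_T$.

Let $a$ be measurable with $\lambda\le a\le\Lambda$, and let $F\in L^2(\Omega_T)$ be symmetric. Suppose that $v\in L^\infty L^2\cap L^2H^1$ is a weak solution of

$$\partial_tv+\nabla\pi=\operatorname{div}(2aDv+F),\qquad\operatorname{div}v=0,\qquad v(0)=v_0.\tag{7}$$

Then $\partial_tv\in L^2H^{-1}$ and $v\in C([0,T];L^2)$. For every $b\in[\lambda,\Lambda]$,

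$$v=e^{bt\Delta}v_0+S_b\big(2(a-b)Dv+F\big).\tag{8}$$

**Scalar equations.** Let $\mathcal L=\partial_t-\operatorname{div}(A\nabla\,\cdot)$. The matrix $A$ is measurable, not necessarily symmetric, and satisfies

$$A\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A|\le\Lambda'.\tag{9}$$

In (P1)–(P3) the constants depend only on $d,\lambda,\Lambda'$ and the indicated parameter.

* **(P1)** *Weak Harnack inequality* [Tr]. If $u\ge0$ and $\mathcal Lu\ge0$ in $Q_{2r}(z)$, and $0<\rho\le\frac12$, then
$$r^{-n}\int_{B_r(x_0)\times(t_0-r^2,\,t_0-2\rho^2r^2)}u\le C_\rho\inf_{Q_{\rho r}(z)}u.$$
* **(P2)** *Oscillation decay* [LSU, Tr]. If $\mathcal Lu=0$ in $Q_r$, then $\operatorname{osc}_{Q_{r/2}}u\le c_*\operatorname{osc}_{Q_r}u$, where $c_*<1$.
* **(P3)** *Gaussian bound* [Ar]. The fundamental solution satisfies $\int\Gamma(x,t;y,s)\,dy=1$ and $0\le\Gamma\le C(t-s)^{-d/2}e^{-|x-y|^2/C(t-s)}$.
* **(P4)** *Gradient estimate* [Li, Ch. IV]. Suppose also that $A$ is Hölder continuous and $V$ is bounded. If $u$ is an energy solution of $\mathcal Lu+V\cdot\nabla u=g$ in $Q_r$, $r\le1$, then
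$$\sup_{Q_{r/2}}|\nabla u|\le C\big(r^{-1}\operatorname{osc}_{Q_r}u+r\sup_{Q_r}|g|\big).$$
Here $C$ also depends on the Hölder norm of $A$ and on $\|V\|_\infty$.

**Definition.** Let $0\le f\in L^1(\Omega_T)$ and $\theta_*\le\theta_0\in L^1$. We call $\theta$ a *limit solution with data $(f,\theta_0)$* if it is the $L^1(\Omega_T)$ limit of functions $\theta_k\ge\theta_*$, smooth on $\mathbb T^d\times[0,T)$, which solve

$$\partial_t\theta_k-\operatorname{div}(A_k\nabla\theta_k)=f_k .$$

Here the $A_k$ are smooth and satisfy (9) uniformly in $k$. The pair $(f_k,\theta_k(0))$ is either $(f,\theta_0)$ itself, or its mollification at scale $1/k$ by nonnegative kernels.

Integrating the equation gives

$$\sup_t\|\theta_k(t)\|_1\le E:=\|\theta_0\|_1+\|f\|_1.\tag{10}$$

A drift can be included in the matrix. If $v$ is divergence free with zero mean, put $B_{ij}=\partial_i\Delta^{-1}v_j-\partial_j\Delta^{-1}v_i$. Then $B$ is skew-symmetric, and

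$$v\cdot\nabla\theta=\operatorname{div}(B\nabla\theta),\qquad\|B\|_\infty\le C_p\|v\|_{L^\infty(0,T;L^p)}\quad(p>d).\tag{11}$$

The mean of $v$ is conserved by (1). After a Galilean transformation, we assume that it is zero.

## 3. The viscosity oscillates on few scales

For measurable $a:\Omega_T\to[\lambda,\Lambda]$ define

$$\omega_b(z,r)=\Big(r^{-n}\int_{Q_r(z)\cap\{t>0\}}|a-b|^n\Big)^{1/n},\qquad\omega(z,r)=\min_{b\in[\lambda,\Lambda]}\omega_b(z,r).$$

Then $\omega_b\le C$, and $\omega_b(z,r)\le (R/r)\,\omega_b(z,R)$ for $r\le R$.

We say that $a$ has **sparse oscillation** if for all $\varepsilon,\eta>0$ there is $C_{\varepsilon,\eta}$ such that

$$\#\{0\le j\le J:\ \omega(z,r_j)>\varepsilon\}\le\eta J+C_{\varepsilon,\eta}\qquad\text{for all }z\text{ and }J.\tag{12}$$

The exceptional scales may depend on $z$ and may be arbitrarily small.

**Proposition 3.** *Assume (H1), (H2). If $\theta$ is a limit solution, then $\nu(\theta)$ has sparse oscillation.*

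*Proof.* For fixed $z$ and $r$, the quantity $\omega(z,r)$ is continuous under $L^1$ convergence of $\theta$. It therefore suffices to prove (12) for the approximations $\theta_k$, with a constant independent of $k$. We drop the index $k$. Fix $z,\varepsilon,\eta$, and call $j$ *bad* if $\omega(z,r_j)>\varepsilon$.

*Large scales.* Let $j_0$ be the least $j\ge0$ with $r_j^2\le t_0$. We always have $\omega(z,r)^n\le|B_1|\Lambda^nt_0/r^2$. So a bad index $1\le j\le j_0$ satisfies
$$t_0/4<r_j^2<|B_1|\Lambda^n\varepsilon^{-n}t_0 .$$
The number of such indices is bounded independently of $z$.

*A sufficient condition for a good scale.* For $j\ge j_0$ let $m_j=\inf_{Q_{r_j}(z)}\theta$. This sequence is nondecreasing, and by (10),

$$\theta_*\le m_j\le CE\,2^{dj}.\tag{13}$$

Choose $\rho=2^{-L}$ with $L\ge1$, then $M\ge1$, and $\varepsilon'>0$, so that
$$\Lambda^n\big(2|B_1|\rho^2+C_\rho/M\big)\le\varepsilon^n/2,\qquad |B_1|(\varepsilon')^n\le\varepsilon^n/2.$$

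Let $j>j_0$ and put $e_j=m_{j+L}-m_{j-1}$. Apply (P1) to the nonnegative supersolution $\theta-m_{j-1}$ on $Q_{2r_j}$. By Chebyshev's inequality,
$$m_{j-1}\le\theta\le m_{j-1}+Me_j$$
on $Q_{r_j}$, outside a set of measure at most $(2|B_1|\rho^2+C_\rho/M)r_j^n$. This remains true if $e_j=0$. Taking $b=\nu(m_{j-1})$, we see that $j$ is not bad if

$$|\nu(s)-\nu(m_{j-1})|\le\varepsilon'\qquad\text{for all }s\in[m_{j-1},\,m_{j-1}+Me_j].\tag{14}$$

*Counting.* Choose $N>1$ with $(L+1)d\log2\le\eta\log N$. By (H2), there is $\Theta\ge\theta_*$ such that
$$|\nu(s)-\nu(m)|\le\varepsilon'\qquad\text{if }m\ge\Theta\text{ and }m\le s\le(1+MN)m.$$
By uniform continuity, there is $e_*\in(0,1)$ such that the same inequality holds if $\theta_*\le m\le\Theta$ and $m\le s\le m+Me_*$. By (14), every bad $j>j_0$ satisfies one of the following:

1. $m_{j+L}>Nm_{j-1}$;
2. $m_{j-1}\le\Theta$ and $m_{j+L}-m_{j-1}>e_*$.

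In case 2, the nondecreasing sequence $\min(m_i,\Theta+1)$ increases by at least $e_*$ between $i=j-1$ and $i=j+L$. Hence case 2 occurs at most $(L+1)(\Theta+1)/e_*$ times.

For case 1, telescoping and (13) give
$$\sum_{j=j_0+1}^J\log\frac{m_{j+L}}{m_{j-1}}\le(L+1)\log\frac{m_{J+L}}{\theta_*}\le(L+1)\big(dJ\log2+C\big).$$
So case 1 occurs for at most $\eta J+C$ indices $j\le J$. No constant depends on $z$ or $k$. ∎

## 4. The Stokes system with sparsely oscillating viscosity

**Proposition 4.** *Let $v$ solve (7), where $a$ has sparse oscillation. Suppose that $v_0\in C^\alpha$ with $0<\alpha<1$, and that $F\in\mathcal M_\beta$ with $\beta\ge1-\alpha$. Then $Dv\in\mathcal M_{\beta'}$ for every $\beta'>\beta$.*

*Proof.* In this proof $C$ depends only on $d,\lambda,\Lambda,\alpha,\beta$. Fix $z$ and $r\le1$.

Take $\varphi\in C_c^\infty(B_{2r}(x_0))$ with $0\le\varphi\le1$, $\varphi=1$ on $B_r(x_0)$, and $|\nabla\varphi|\le C/r$. As in [GS], we subtract a weighted mean:
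$$c(t)=\frac{\int\varphi^2v(t)}{\int\varphi^2},\qquad w=v-c(t).$$
For every vector $c'$ we have $\|w(t)\|_{L^2(B_{2r})}\le C\|v(t)-c'\|_{L^2(B_{2r})}$. Define
$$Y=r^{-1}[w]_{2r},\qquad Z=\sum_{k\ge1}\big([Dv]_{2^kr}+[F]_{2^kr}\big),\qquad I_0=r^{\alpha-1}\|v_0\|_{C^\alpha}.$$
The series converges by (4).

*Step 1: the pressure.* Let $\sigma=2aDv+F$, so that $\pi=\Delta^{-1}\operatorname{div}\operatorname{div}\sigma$. This is a singular integral whose kernel has gradient $O(|x|^{-d-1})$. Split $\sigma(t)$ into its parts inside and outside $B_{4r}$. For a suitable function $\bar\pi(t)$, this gives
$$\|\pi(t)-\bar\pi(t)\|_{L^2(B_{2r})}\le C\|\sigma(t)\|_{L^2(B_{4r})}+Cr^{1+d/2}\sum_{R=2^kr,\ k\ge3}R^{-d-1}\int_{B_R}|\sigma(t)|.$$
Apply the Cauchy–Schwarz inequality on $B_R$, and take the $L^2$ norm over $(t_0-4r^2,t_0)$. Since $1+d/2=n/2$, we obtain

$$[\pi-\bar\pi]_{2r}\le C\sum_{k\ge2}[\sigma]_{2^kr}\le CZ.\tag{15}$$

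*Step 2: the local energy inequality.* We have $\int\varphi^2w=0$ and $\operatorname{div}w=0$, and $\sigma$ is symmetric. Hence
$$\frac12\frac d{dt}\int\varphi^2|w|^2+\int\varphi^2\sigma:Dv=-\int\big(\sigma-(\pi-\bar\pi)I\big):(w\otimes\nabla\varphi^2).$$
Multiply by a time cutoff which vanishes for $t\le t_0-4r^2$, equals one for $t\ge t_0-r^2$, and has derivative $O(r^{-2})$. Integrate over $(0,t_0)$. The term at $t=0$ is at most $Cr^{d+2\alpha}\|v_0\|_{C^\alpha}^2$. Apply Young's inequality to $F:Dv$, use (15), and divide by $r^n$. The result is

$$[Dv]_r^2\le C\big(Y^2+YZ+[F]_{2r}^2+I_0^2\big).\tag{16}$$

*Step 3: estimate of $Y$.* Fix $b\in[\lambda,\Lambda]$ and put $G=2(a-b)Dv+F$. By (8),
$$v=e^{bt\Delta}v_0+S_b(G1_{Q_{4r}})+S_b(G1_{Q_{4r}^c}).$$
Let $s=2n/(n+2)$, so that $s^*=2$. We estimate the three terms on $Q_{2r}$.

* At each time, the spatial oscillation of the first is at most $CrI_0$.
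* By (6), the $L^2$ norm of the second is at most $C\|G\|_{L^s(Q_{4r})}$.
* By (5), the gradient of the third is bounded by $C\sum_{k\ge3}(2^kr)^{-n}\int_{Q_{2^kr}}|G|$.

Hölder's inequality gives
$$R^{-n}\int_{Q_R}|G|\le CR^{-n/s}\|G\|_{L^s(Q_R)}\le C\big(\omega_b(z,R)[Dv]_R+[F]_R\big).$$
Since $n/s=1+n/2$, we conclude that for every $b\in[\lambda,\Lambda]$,

$$Y\le CI_0+C\sum_{k\ge2}\big(\omega_b(z,2^kr)[Dv]_{2^kr}+[F]_{2^kr}\big).\tag{17}$$

*Step 4: iteration.* By the hypotheses and (4), there is $N_0>0$, independent of $z$ and of $r\le1$, such that
$$I_0+\sum_{k\ge1}[F]_{2^kr}+\sum_{k\ge0}[Dv]_{2^k}\le N_0r^{-\beta}.$$
For a constant $N\ge1$ to be chosen, let
$$X_j=\max\Big\{NN_0,\ \max_{0\le i\le j}r_i^\beta[Dv]_{r_i}\Big\}.$$
Then $X_0=NN_0$.

Take $r=r_j$ with $j\ge1$. For $1\le k\le j$ we have $r^\beta[Dv]_{2^kr}\le2^{-\beta k}X_{j-1}$. Together with (17), this gives $r^\beta(Y+Z)\le CX_{j-1}$. By (16),

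$$X_j\le C_0X_{j-1},\tag{18}$$

where $C_0\ge2$ does not depend on $N$.

Now suppose that $j\ge L$ and $\omega(z,r_{j-L})\le\varepsilon$. Choose $b$ attaining this minimum. Then $\omega_b(z,2^kr)\le2^L\varepsilon$ for $k\le L$. Splitting the sum in (17) at $k=L$ gives
$$r^\beta Y\le C\big(N^{-1}+2^L\varepsilon+2^{-\beta L}\big)X_{j-1}.$$
Insert this in (16), using $r^\beta(Y+Z)\le CX_{j-1}$ once more:
$$\big(r^\beta[Dv]_r\big)^2\le C\big(N^{-1}+2^L\varepsilon+2^{-\beta L}\big)X_{j-1}^2.$$
Fix $N$ and $L$ large, and then $\varepsilon$ small, so that the right side is at most $X_{j-1}^2$. For every such $j$ we then have $X_j=X_{j-1}$.

For the remaining indices we use (18). By (12), for every $\eta>0$,
$$r_J^\beta[Dv]_{z,r_J}\le X_J\le NN_0\,C_0^{\,L+\eta J+C_{\varepsilon,\eta}},$$
uniformly in $z$. Choose $\eta$ with $\eta\log_2C_0\le\beta'-\beta$. This proves the claim for dyadic radii, and hence for all $r\le1$. ∎

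**Lemma 5.** *Let $G\in\mathcal M_\beta$.*

*(i) If $0<\beta<1$, then $S_bG$ is bounded and is $C^{1-\beta}$ in $x$, uniformly in $t$.*

*(ii) If $d=2$ and $\beta>1$, then $|S_bG|^2\in\mathcal M_{2\beta-2}$.*

*Proof.* The integral $\int_{Q_R}|G|$ is at most $CR^{n-\beta}$ for $R\le1$, and at most $CR^d$ for $R\ge1$. All sums below are over dyadic $R$.

(i) By (5), $|S_bG|\le C\sum_{R\le1}R^{1-\beta}+C\sum_{R\ge1}R^{-1}\le C$. For $\ell=|x-x'|\le1/4$, use (5) with $m=0$ at distances up to $4\ell$ and with $m=1$ beyond:
$$|S_bG(x,t)-S_bG(x',t)|\le C\sum_{R\le4\ell}R^{1-\beta}+C\ell\sum_{\ell\le R\le1}R^{-\beta}+C\ell\le C\ell^{1-\beta}.$$

(ii) Here $n=4$. By (6), $\|S_b(G1_{Q_{2r}})\|_4\le C\|G\|_{L^2(Q_{2r})}\le Cr^{2-\beta}$. By (5), $|S_b(G1_{Q_{2r}^c})|\le Cr^{1-\beta}$ on $Q_r$. Hence
$$\big[\,|S_bG|^2\big]_r=r^{-2}\|S_bG\|_{L^4(Q_r)}^2\le Cr^{2-2\beta}.\qquad∎$$

## 5. From Morrey bounds to smoothness

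From now on, $F=H-v\otimes v$ for system (1), and $F=H$ for the Stokes–Fourier system.

**Proposition 6.** *Let $d\ge2$ and assume (H1), (H2). Let $(v,\theta)$ solve either system in distributions, with $v\in L^\infty L^2\cap L^2H^1$ and $v_0$ Hölder continuous. Suppose that*

* *$\theta$ is a limit solution with data $(f,\theta_0)$, where $f=2\nu(\theta)|Dv|^2$;*
* *$F\in\mathcal M_\beta$ for some $\beta<1$.*

*Then $(v,\theta)$ is smooth on $\mathbb T^d\times(0,T]$. If $\theta_0$ is also Hölder continuous, then $v$ is bounded, $\theta$ is Hölder continuous up to $t=0$ with $\theta(0)=\theta_0$, and (3) holds.*

*Proof.* Put $a=\nu(\theta)$. By Propositions 3 and 4, after increasing $\beta<1$ we have
$$Dv,\ F\in\mathcal M_\beta,\qquad v_0\in C^{1-\beta}.$$
By (8) and Lemma 5(i), $v$ is bounded and uniformly Hölder continuous in $x$. The same is then true of $F$.

*Step 1: $\theta$ is Hölder continuous.* We have $\int_{Q_R}f\le CR^{n-2\beta}$ for $R\le2$, uniformly in the base point. Mollification preserves this bound.

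Write $\theta_k=\theta_k^0+u_k$. Here $\theta_k^0$ solves the homogeneous equation with initial value $\theta_k(0)$, and $u_k=\iint\Gamma_kf_k$. For $t<0$ put $u_k=0$ and $A_k=\lambda I$.

Summing (P3) over dyadic shells shows that $u_k\le C$. It also shows that the potential of $f_k1_{Q_r(z)}$ is at most
$$C\sum_{R\le2r}R^{-d}R^{n-2\beta}\le Cr^{2-2\beta}$$
on $Q_r(z)$. The rest of $u_k$ solves the homogeneous equation in $Q_r(z)$. Hence (P2) gives
$$\operatorname{osc}_{Q_{r/2}}u_k\le c_*\operatorname{osc}_{Q_r}u_k+Cr^{2-2\beta}.$$
By iteration, the $u_k$ are uniformly Hölder continuous up to $t=0$.

By (P3) and (P2), the $\theta_k^0$ are uniformly bounded and Hölder continuous on $\{t\ge\tau\}$ for each $\tau>0$. If $\theta_0\in C^\alpha$, then (P3) also gives
$$|\theta_k^0(x,t)-\theta_k(x_0,0)|\le C(|x-x_0|+\sqrt t)^\alpha .$$
Together with (P2), this gives uniform Hölder continuity up to $t=0$. All these bounds pass to $\theta$.

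Finally, test the equation for $\theta_k$ with $\theta_k$ times a time cutoff. This bounds $\theta_k$ in $L^2(\tau,T;H^1)$. So $\theta$ is an energy solution of its equation for $t>0$.

By restarting at an arbitrarily small positive time if necessary, we may now assume that $\theta$ is Hölder continuous on $\mathbb T^d\times[0,T]$. Fix $\gamma\in(0,1)$ such that $\theta$ is $\gamma$-Hölder in the parabolic metric and $F$ is uniformly $\gamma$-Hölder in $x$.

*Step 2: the velocity gradient.* Fix $z=(x_0,t_0)$ and let $b=a(z)$. Since $S_b$ annihilates functions of time,
$$v=e^{bt\Delta}v_0+S_bG,\qquad G=2(a-b)Dv+F-F(x_0,t).$$
We have $[G]_R\le CR^\gamma([Dv]_R+1)$ for $R\le1$, and $[G]_R\le C/R$ for $R\ge1$. Also $\|\nabla e^{bt\Delta}v_0\|_\infty\le Ct^{-\beta/2}$.

Suppose that $r_j^2\le t_0/2$. Apply the $L^2$ gradient bound in (6) to $G1_{Q_{2r_j}}$, and (5) to the rest of $G$. With $y_i=[Dv]_{r_i}$, this gives

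$$y_j\le[\nabla v]_{r_j}\le Ct_0^{-\beta/2}+C\sum_{0\le i<j}2^{-\gamma i}y_i .\tag{19}$$

If instead $r_j^2>t_0/2$, then $y_j\le Ct_0^{-\beta/2}$, because $Dv\in\mathcal M_\beta$. Since $\sum_i2^{-\gamma i}<\infty$, the discrete Gronwall lemma gives $y_j\le Ct_0^{-\beta/2}$ for all $j$. Insert this in (19) and let $j\to\infty$. Lebesgue's differentiation theorem yields
$$|\nabla v|\le Ct^{-\beta/2}\quad\text{a.e.}$$

*Step 3: the temperature gradient.* Now $f\le Ct^{-\beta}$. Apply (P4) with $A=\kappa(\theta)I$ and $r=\min(1,\sqrt t/2)$:
$$\|\nabla\theta(t)\|_\infty\le C\big(t^{(\gamma-1)/2}+t^{1/2-\beta}\big).$$
This proves (3) with $\delta=\frac12\min(\gamma,1-\beta)$.

*Step 4: higher derivatives.* Let $u=(v,\theta)$. Both $u$ and $\nabla u$ are bounded on $\{t\ge\tau\}$. We show by induction on $k$ that $u\in L^2(\tau,T;H^k)$ for every $\tau>0$. This holds for $k=1$.

Assume it for $k$, and apply a spatial derivative $\partial$ of order $k-1$ to the equations:
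$$\partial_t\partial v+\nabla\partial\pi-\operatorname{div}(2aD\partial v)=g_1,\qquad\partial_t\partial\theta-\operatorname{div}(\kappa(\theta)\nabla\partial\theta)=g_2 .$$
Apart from derivatives of $H$, each term of $g_1$ and $g_2$ is a smooth function of $u$ times a product
$$\nabla^{m_1}(\nabla u)\cdots\nabla^{m_l}(\nabla u),\qquad m_1+\dots+m_l\le k-1 .$$
Since $\nabla u$ is bounded, the Gagliardo–Nirenberg inequalities bound its $L^2(\mathbb T^d)$ norm by $C(1+\|u\|_{H^k})$. Thus $g_1,g_2\in L^2(\tau,T;L^2)$.

The coefficients $a$ and $\kappa(\theta)$ are Lipschitz in $x$. So the spatial difference quotients of $\partial u$ solve equations of the same form, with right sides bounded in $L^2(\tau,T;H^{-1})$. Difference quotients preserve the divergence constraint. The energy estimate with a time cutoff gives $\partial u\in L^2(2\tau,T;H^2)$, which completes the induction.

After applying $\mathbb P$ to the momentum equation, the equations now give $\partial_tu\in L^2(\tau,T;H^k)$ for all $k$. Hence $u\in C([\tau,T];H^k)$ for all $k$. Differentiating the equations in time proves smoothness. ∎

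**Proof of Theorem 2.** The energy identity gives $v\in L^\infty L^2\cap L^2H^1$ on $(0,T)$. Thus $f\in L^1(\Omega_T)$ and $\theta\in L^\infty L^1$.

The constant sequence $\theta_k=\theta$ shows that $\theta$ is a limit solution. For (1) take $A_k=\kappa(\theta)I-B$, which is bounded by (11). For the Stokes–Fourier system take $A_k=\kappa(\theta)I$. In both cases $F$ is bounded, so Proposition 6 applies. ∎

## 6. Weak solutions in two dimensions

Now let $d=2$, so that $n=4$. By Ladyzhenskaya's inequality, $L^\infty L^2\cap L^2H^1\subset L^4(\Omega_T)$. We must verify the hypotheses of Proposition 6 for an arbitrary weak solution.

We use the perturbation argument of Meyers and Gröger [Gr]. Consider the operators
$$G\mapsto2\Lambda DS_\Lambda G\quad(G\text{ symmetric}),\qquad h\mapsto\Lambda\Delta(\partial_t-\Lambda\Delta)^{-1}h,$$
with zero initial data. By the energy identities, both have norm at most one on $L^2(\Omega_T)$. Both are bounded on $L^3(\Omega_T)$. By interpolation, there are $p_0\in(2,3)$ and $q_0<1$ such that for either operator

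$$(1-\lambda/\Lambda)\,\|\cdot\|_{L^p\to L^p}\le q_0\qquad(2\le p\le p_0).\tag{20}$$

We also use the following elementary fact.

**(V)** Let $U$ be bounded on $L^p(\Omega_T)$ and causal: if $h=0$ before time $t$, then so is $Uh$. Suppose that $(0,T)$ is divided into $N$ intervals $J$, with $\|1_JU1_J\|\le q<1$ on each. Then $I-U$ is invertible, with a bound depending only on $N$, $q$ and $\|U\|$.

Indeed, $I-U$ is block triangular, and its diagonal blocks are inverted by Neumann series.

**Lemma 7.** *Let $v$ solve (7) with $F=H-v\otimes v$ and any measurable $a$ with values in $[\lambda,\Lambda]$. Suppose that $v_0\in H^1$ or $v_0\in C^\alpha$. Then for some $p\in(2,p_0]$,*
$$\nabla v\in L^p(\Omega_T),\qquad v\in L^{p^*}(\Omega_T)\cap L^\infty(0,T;L^p),\qquad p^*=\frac{4p}{4-p}>4.$$

*Proof.* Let $v^0=e^{\Lambda t\Delta}v_0$. In the two cases, $\|\nabla v^0(t)\|_p$ is at most $Ct^{1/p-1/2}$ and $Ct^{(\alpha-1)/2}$, respectively. So for $p>2$ close to $2$ we have $\nabla v^0\in L^p(\Omega_T)$ and $v^0\in L^\infty(0,T;L^{p^*})$.

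By (8), $v=v^0+S_\Lambda G$, where $G=2(a-\Lambda)Dv+F\in L^2$. Write $\odot$ for the symmetrized tensor product, and define
$$UG'=2(a-\Lambda)DS_\Lambda G'-(S_\Lambda G')\odot v .$$
Then
$$(I-U)G=2(a-\Lambda)Dv^0-v^0\odot v+H\in L^p .$$
By (6) and (20), $\|1_JU1_J\|\le q_0+C\|v\|_{L^4(\mathbb T^2\times J)}$, both on $L^2$ and on $L^p$. By (V), $I-U$ is invertible on both spaces. Hence $G\in L^p$.

The conclusions follow from (6) and from
$$\|S_\Lambda G(t)\|_p\le C\int_0^t(t-s)^{-1/2}\|G(s)\|_p\,ds\le C\|G\|_{L^p(\Omega_T)}.\qquad∎$$

The next lemma identifies the given temperature with the solution of the frozen scalar problem. Its proof uses duality with an exponent slightly above two, as in [CDF].

**Lemma 8.** *Let $v\in L^4(\Omega_T)$ be divergence free, let $0\le f\in L^1(\Omega_T)$, and let $\theta_*\le\theta_0\in L^1$. There is exactly one $\theta\ge\theta_*$ in $\bigcap_{s<2}L^s(\Omega_T)$ that satisfies (2). Moreover:*

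* *it is smooth if the data are smooth;*
* *it depends continuously, in $L^1(\Omega_T)$, on $(v,f,\theta_0)\in L^4\times L^1\times L^1$;*
* *bounded sets of data give relatively compact sets of solutions in $L^1(\Omega_T)$.*

*Proof. Stability.* Let $\theta$ and $\tilde\theta$ be solutions for two sets of data. Write $K(\theta)-K(\tilde\theta)=b\,(\theta-\tilde\theta)$, where $b$ is measurable with values in $[\lambda,\Lambda]$.

Let $p=p_0$. For $h\in L^p(\Omega_T)$, let $\zeta$ solve $\partial_t\zeta+\Lambda\Delta\zeta=h$ with $\zeta(T)=0$. Since $2<p<4$,
$$\|\partial_t\zeta\|_p+\|\nabla^2\zeta\|_p+\|\nabla\zeta\|_{p^*}+\|\zeta\|_\infty\le C\|h\|_p .$$
We have $p'<2$ and $\frac1{p'}+\frac14+\frac1{p^*}=1$. So, by approximation of $h$, the function $\zeta$ is admissible in (2). Subtracting the two identities gives
$$\Big|\int_{\Omega_T}(\theta-\tilde\theta)(\partial_t\zeta+b\Delta\zeta+v\cdot\nabla\zeta)\Big|\le C\|h\|_p\,\mathcal E,$$
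where
$$\mathcal E=\|\tilde\theta\|_{p'}\|v-\tilde v\|_4+\|f-\tilde f\|_1+\|\theta_0-\tilde\theta_0\|_1 .$$

The expression $\partial_t\zeta+b\Delta\zeta+v\cdot\nabla\zeta$ equals $(I-U)h$, where $Uh=(\Lambda-b)\Delta\zeta-v\cdot\nabla\zeta$. After time reversal, (20) and (V) apply to $U$ as in Lemma 7. So $(I-U)h$ ranges over all of $L^p$, with $\|h\|_p\le C\|(I-U)h\|_p$. Therefore

$$\|\theta-\tilde\theta\|_{p'}\le C\mathcal E.\tag{21}$$

The constant depends only on $T,\lambda,\Lambda$ and a bound for $\|v\|_4$. This proves uniqueness and continuity.

*Existence and compactness.* For smooth data there is a smooth solution [LSU, Ch. V], and $\theta\ge\theta_*$ by the maximum principle. It satisfies $\sup_t\|\theta(t)\|_1\le E$, with $E$ as in (10).

As in [BG], we test with a power of the solution, namely $\theta^{-s}$ with $0<s<1$. This gives
$$\int_{\Omega_T}\theta^{-1-s}|\nabla\theta|^2\le C(s,E).$$
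Hence $\theta^{(1-s)/2}$ is bounded in $L^\infty L^2\cap L^2H^1\subset L^4$. So $\theta$ is bounded in every $L^q(\Omega_T)$ with $q<2$. By the Cauchy–Schwarz inequality, $\nabla\theta$ is bounded in $L^1(\Omega_T)$. By the equation, $\partial_t\theta$ is bounded in $L^1(0,T;H^{-4})$. The Aubin–Lions–Simon lemma [Si] gives relative compactness in $L^1(\Omega_T)$.

For general data, mollify $(v,f,\theta_0)$. This does not increase their norms. By (21), the corresponding solutions converge in $L^{p'}$. The limit solves (2), and it inherits the bounds and the compactness. ∎

### Proof of Theorem 1

**Existence.** Given $\tilde\theta\in L^1(\Omega_T)$ with $\tilde\theta\ge\theta_*$, solve the two-dimensional Navier–Stokes equations with the prescribed viscosity $a=\nu(\tilde\theta)$. The classical Galerkin and energy arguments use only $\lambda\le a\le\Lambda$. They give a unique solution $v$, bounded in $L^\infty L^2\cap L^2H^1$ independently of $\tilde\theta$. For two viscosities they give
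$$\|v-v'\|_{L^\infty L^2\cap L^2H^1}\le C\|(a-a')Dv\|_2 .$$
By dominated convergence, $\tilde\theta\mapsto(v,2a|Dv|^2)$ is continuous from $L^1$ to $L^4\times L^1$.

Let $\theta$ be the solution given by Lemma 8 for these data and $\theta_0$. The map $\tilde\theta\mapsto\theta$ is continuous and has relatively compact range. Schauder's theorem gives a fixed point, which is a weak solution.

**Regularity when $v_0\in C^\alpha$.** Let $(v,\theta)$ be any weak solution. Freeze $v$ and $f=2\nu(\theta)|Dv|^2$. By Lemma 8, $\theta$ is the $L^1$ limit of the smooth solutions $\theta_k$ with mollified data $(v_k,f_k,\theta_{0,k})$.

By Lemma 7, the $v_k$ are bounded in $L^\infty(0,T;L^p)$ for some $p>2$. By (11), the matrices $A_k=\kappa(\theta_k)I-B_k$ satisfy (9) uniformly. Thus $\theta$ is a limit solution. By Proposition 3, $\nu(\theta)$ has sparse oscillation.

Let $\beta_*=\inf\{\beta>0:F\in\mathcal M_\beta\}$. By Lemma 7, $F\in L^{p^*/2}(\Omega_T)$, so $\beta_*\le8/p^*<2$.

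Suppose that $\beta_*\ge1$. For every $\beta>\beta_*$, Proposition 4 gives $Dv,F\in\mathcal M_\beta$. Then (8) and Lemma 5(ii) give $|v|^2\in\mathcal M_{2\beta-2}$, and so $F\in\mathcal M_{2\beta-2}$. Letting $\beta\downarrow\beta_*$, we get $\beta_*\le2\beta_*-2$. This contradicts $\beta_*<2$.

Hence $\beta_*<1$, and Proposition 6 applies. The solution is smooth for $t>0$. If $\theta_0$ is also Hölder continuous, the solution is bounded and satisfies (3).

**Regularity for general data.** For almost every $\tau$, the restriction to $(\tau,T)$ is a weak solution with data $(v(\tau),\theta(\tau))\in H^1\times L^1$. By Lemma 7, $v(\tau')\in W^{1,p}\subset C^{1-2/p}$ for almost every $\tau'>\tau$. Restart at such a time and apply the previous case. Since $\tau'$ can be arbitrarily small, this proves (a).

**Uniqueness.** Let $(v_i,\theta_i)$, $i=1,2$, be weak solutions with the same Hölder data. Both are bounded, and smooth for $t>0$. By (3),
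$$W(t)=1+\sum_{i=1}^2\big(\|\nabla v_i(t)\|_\infty^2+\|\nabla\theta_i(t)\|_\infty^2\big)\in L^1(0,T).$$

Let $w=v_1-v_2$ and $\vartheta=\theta_1-\theta_2$. Both tend to zero in $L^2$ as $t\to0$. The functions $\nu$ and $\kappa$ are Lipschitz on a bounded interval containing the values of both temperatures. Test the differences of the equations with $w$ and $\vartheta$. With $\|\cdot\|$ the $L^2(\mathbb T^2)$ norm, we get
$$\tfrac12\tfrac d{dt}\|w\|^2+2\lambda\|Dw\|^2\le CW^{1/2}\big(\|w\|^2+\|\vartheta\|\,\|Dw\|\big),$$
$$\tfrac12\tfrac d{dt}\|\vartheta\|^2+\lambda\|\nabla\vartheta\|^2\le CW^{1/2}\|\vartheta\|\big(\|\nabla\vartheta\|+\|w\|+\|Dw\|\big)+CW\|\vartheta\|^2 .$$
Add these and apply Young's inequality:
$$\tfrac d{dt}\big(\|w\|^2+\|\vartheta\|^2\big)\le CW\big(\|w\|^2+\|\vartheta\|^2\big).$$
Gronwall's lemma gives $w=0$ and $\vartheta=0$. This proves (b). ∎

## References

[ABK] A. Abbatiello, M. Bulíček, P. Kaplický, *On solutions for a generalized Navier–Stokes–Fourier system fulfilling entropy equality*, arXiv:2201.07024.

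[Ar] D. G. Aronson, *Non-negative solutions of linear parabolic equations*, Ann. Scuola Norm. Sup. Pisa 22 (1968).

[BFM] M. Bulíček, E. Feireisl, J. Málek, *A Navier–Stokes–Fourier system for incompressible fluids with temperature dependent material coefficients*, Nonlinear Anal. Real World Appl. 10 (2009).

[BG] L. Boccardo, T. Gallouët, *Non-linear elliptic and parabolic equations involving measure data*, J. Funct. Anal. 87 (1989).

[BKM] M. Bulíček, P. Kaplický, J. Málek, *An $L^2$-maximal regularity result for the evolutionary Stokes–Fourier system*, Appl. Anal. 90 (2011), 31–45.

[BMS] M. Bulíček, J. Málek, T. N. Shilkin, *On the regularity of two-dimensional unsteady flows of heat-conducting generalized Newtonian fluids*, Nonlinear Anal. Real World Appl. 19 (2014), 89–104.

[CDF] J. A. Cañizo, L. Desvillettes, K. Fellner, *Improved duality estimates and applications to reaction-diffusion equations*, Comm. Partial Differential Equations 39 (2014).

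[Co] L. Consiglieri, *Weak solutions for a class of non-Newtonian fluids with energy transfer*, J. Math. Fluid Mech. 2 (2000).

[CT] *On the continuity in time of solutions to a generalized Navier–Stokes–Fourier system*, arXiv:2510.21218.

[GG] M. Giaquinta, E. Giusti, *On the regularity of the minima of variational integrals*, Acta Math. 148 (1982).

[GL] A. Glitzky, M. Liero, *Uniqueness and regularity of weak solutions of a drift-diffusion system for perovskite solar cells*, arXiv preprint, November 2024.

[Gr] K. Gröger, *A $W^{1,p}$-estimate for solutions to mixed boundary value problems for second order elliptic differential equations*, Math. Ann. 283 (1989).

[GS] M. Giaquinta, M. Struwe, *On the partial regularity of weak solutions of nonlinear parabolic systems*, Math. Z. 179 (1982).

[GW] *Global well-posedness for the 2D incompressible heat conducting Navier–Stokes equations with temperature-dependent coefficients and vacuum*, arXiv:2401.06433.

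[Li] G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[LR] P. G. Lemarié-Rieusset, *Recent Developments in the Navier–Stokes Problem*, Chapman & Hall/CRC, 2002.

[LSU] O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, *Linear and Quasilinear Equations of Parabolic Type*, AMS, 1968.

[Si] J. Simon, *Compact sets in the space $L^p(0,T;B)$*, Ann. Mat. Pura Appl. 146 (1987).

[SWY] F. Shi, W. Wang, G. Yang, *Global regularity for the chemotaxis–Stokes system with signal consumption in $\mathbb R^3$*, arXiv:2609.35204.

[Tr] N. S. Trudinger, *Pointwise estimates and quasilinear parabolic equations*, Comm. Pure Appl. Math. 21 (1968).
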